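\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\bk}{\mathbf k}
\newcommand{\sD}{\mathsf D}
\newcommand{\sL}{\mathsf L}
\newcommand{\sM}{\mathsf M}
\newcommand{\sS}{\mathsf S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Non-vanishing for $\GL(n)\times\GL(n-2)$]{Fourier--Jacobi coefficients and a positive proportion of non-vanishing for $L$-functions on $\GL(n)\times\GL(n-2)$}
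\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a bound of the conjectured order for the second moment of central $L$-values on $\GL(n)\times\GL(n-2)$, as the level and nebentypus of the smaller form vary. The long sums in this moment are dominated by the norms of the Fourier--Jacobi coefficients of a cusp form on $\GL(n)$. Their sum over the level is an integral over an orbit of the Jacobi group, and this orbit equidistributes. As an application we show that for every $n\ge4$ and every unitary cuspidal automorphic representation $\Pi$ of $\GL(n)$ over $\Q$, a positive proportion of the Maa{\ss} cusp forms $\pi$ on $\GL(n-2)$, ordered by analytic conductor, satisfy $L(1/2,\Pi\times\pi)\ne0$. No self-duality, temperedness or ramification hypothesis is placed on $\Pi$.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to control mean squares of Rankin--Selberg $L$-functions on $\GL(n)\times\GL(n-2)$ in arbitrary rank, with enough precision to insert a mollifier.

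The motivation is the following question. Let $\Pi$ be a cuspidal automorphic representation of $\GL(n)$ over $\Q$, and let $m<n$. Is there a cusp form $\pi$ on $\GL(m)$ with $L(1/2,\Pi\times\pi)\ne0$, and how many are there? One expects that almost every $\pi$ has this property unless a root number forbids it. For $m=1$, infinitely many were found by Luo \cite{Lu} when $n=3$ and by Radziwi{\l}{\l} and Yang \cite{RY} when $n=4$. When the ranks differ by one, the central value is a period over a reductive subgroup, and there are results of Li \cite{Li}, Jana and Nunes \cite{JN} and Yang \cite{Ya}, among others. The last of these varies the form on the larger group and gives a small power of the size of the family.

Blomer, Li and Miller \cite{BLM} treated $(n,m)=(4,2)$ by spectral reciprocity. For $\Pi$ self-dual and unramified they found $\gg\log\log T$ Maa{\ss} forms of level one and spectral parameter at most $T$ with non-zero central value. Our main application (Theorem~\ref{thm3}) gives a positive proportion of all Maa{\ss} forms on $\GL(n-2)$, for every $n\ge4$ and every $\Pi$.

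\subsection{A sharp second moment}\label{sec:family}
Throughout, $n\ge4$, $m=n-2$, $\vartheta=1/(n^2+1)$, and $\Pi$ is a fixed unitary cuspidal automorphic representation of $\GL(n,\A)$, where $\A$ is the adele ring of $\Q$. Global $L$-functions do not include their archimedean factors.

Fix a finite set $S$ of primes which contains the ramified primes of $\Pi$ and all primes below a sufficiently large constant depending on $n$. For $p\in S$ fix a unitary supercuspidal representation $\tau_p$ of $\GL(m,\Q_p)$ with $L(s,\Pi_p\times\tau_p)=1$. This condition excludes only finitely many $\tau_p$ up to unramified twist. For squarefree $q$ prime to $S$, let $\cF_q$ be the set of unitary cuspidal automorphic representations $\pi$ of $\GL(m,\A)$, with central character of finite order, such that
\begin{itemize}
\item $\pi_\infty$ is spherical, that is, it has an $\mathrm O(m)$-fixed vector;
\item $\pi_p$ is an unramified twist of $\tau_p$ for $p\in S$;
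\item $\pi_p$ has conductor $p$ and ramified central character for $p\mid q$;
\item $\pi_p$ is unramified at all other primes.
\end{itemize}
Let $\nu_\pi\in\mathbb C^m$ be the Langlands parameter of $\pi_\infty$, which is imaginary in the tempered case. Let $\cF_q(T)$ be the subset on which $\|\nu_\pi\|\le T$ and $\|\Re\nu_\pi\|\le\vartheta/2$, in the maximum norm. Finally put
\[
\cQ=\Big\{Q\le q\le2Q:\ q\text{ squarefree and prime to }S,\ \sum_{p\mid q}p^{-\vartheta}\le1\Big\}
\]
and $\cF(Q,T)=\bigcup_{q\in\cQ}\cF_q(T)$. Since $\sum_{p\notin S}p^{-1-\vartheta}$ is small, Markov's inequality gives $|\cQ|\asymp Q$. For large fixed $T$ the family $\cF(Q,T)$ has $\asymp Q^{n-1}$ members, by Lemma~\ref{lem:count} and \cite{BM}. We write $L(1,\pi,\Ad)$ for the residue of $L(s,\pi\times\widetilde\pi)$ at $s=1$.

\begin{theorem}\label{thm1}
For fixed $T$ and $Q\ge2$ we have
\[
\sum_{\pi\in\cF(Q,T)}\frac{|L(1/2,\Pi\times\pi)|^2}{L(1,\pi,\Ad)}\ll Q^{n-1}\log Q.
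\]
\end{theorem}

This is the order predicted for a family with unitary symmetry. For $n=4$ it is a cuspidal analogue of the eighth moment of $\Gamma_1(q)$ $L$-functions, which Chandee and Li \cite{CL} bounded up to $q^\varepsilon$, at a single level, using the large sieve of Iwaniec and Li \cite{IL}. For $n=3$ the corresponding family consists of Dirichlet characters; see \cite{CIS,CKLT}. Second moments for $\GL(n)\times\GL(n)$ were studied through periods by Blomer \cite{Bl1} and Jana \cite{Jn}.

\subsection{Averaging over boundedly many twists}
Let $\ell\notin S$ be a prime, and let $\cE_\ell$ be the set of the $J=(\ell-3)/2$ non-trivial even Dirichlet characters modulo $\ell$. Let $\sM_\eta(\pi)$ be the mollifier defined in \eqref{mollifier}. It is a smooth truncation of the Dirichlet series for $1/L(1/2,\Pi\times\pi\otimes\eta)$ at a small power of $Q$.

\begin{theorem}\label{thm2}
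For fixed $T$ we have
\[
\limsup_{Q\to\infty}\frac1{Q^{n-1}}\sum_{\substack{\pi\in\cF(Q,T)\\ \pi_\ell\text{ unramified}}}\frac1{L(1,\pi,\Ad)}
\Big|\frac1J\sum_{\eta\in\cE_\ell}L(\tfrac12,\Pi\times\pi\otimes\eta)\sM_\eta(\pi)-1\Big|^2\ll\frac1\ell,
\]
with an implied constant independent of $\ell$.
\end{theorem}

Thus, outside a set of $\pi$ of relative weight $O(1/\ell)$, the $L$-function $L(s,\Pi\times\pi)$ of degree $n(n-2)$ has a twist modulo $\ell$ that does not vanish at the centre.

\subsection{Application: a positive proportion of non-vanishing}
Since $\ell$ is fixed while $Q$ grows, twisting by $\eta$ changes the conductor by a bounded factor. The weights $1/L(1,\pi,\Ad)$ can also be removed, and this gives the main result.

\begin{theorem}\label{thm3}
Let $n\ge4$ and let $\Pi$ be a unitary cuspidal automorphic representation of $\GL(n,\A)$. There is $c=c(\Pi)>0$ with the following property. For all large $X$, at least $cX^{n-1}$ unitary cuspidal automorphic representations $\pi$ of $\GL(n-2,\A)$, spherical at infinity, with central character of finite order and analytic conductor at most $X$, satisfy
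\[
L(1/2,\Pi\times\pi)\ne0.
\]
\end{theorem}

Brumley and Mili\'cevi\'c \cite[Theorem 1.1]{BM} showed that the number of all such $\pi$ is asymptotic to a constant times $X^{n-1}$. So Theorem~\ref{thm3} gives a positive proportion in natural density. For $n=4$ their count needs no condition at infinity, and we obtain a positive proportion of all cuspidal representations of $\GL(2)$. Twisting $\Pi$ by $|\det|^{it}$ gives the same statement at each point of the critical line.

\subsection{Heuristics and concluding remarks}
The conductor of $L(s,\Pi\times\pi)$ is about $Q^n$. We use an unbalanced approximate functional equation, with lengths about $Q^{n-1+\delta}$ and $Q^{1-\delta}$. Sums shorter than $Q$ are easy, because the Fourier coefficients of $\pi$ are essentially orthogonal in that range (compare \cite[Theorem 4]{Bl2}). The problem lies in the lengths $Q^x$ with $1\lesssim x\lesssim n-1$.

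Let $R\subset\GL(n)$ be the Jacobi group, the semidirect product of $\GL(m)$ with a Heisenberg group of dimension $2m+1$. Expand a form $\phi\in\Pi$ along the centre of the Heisenberg group. The coefficient of index $q$ gives an automorphic function of level $q$ on $\GL(m)$, whose spectral components are pieces of the series $L(1/2,\Pi\times\pi)$. Parseval's identity therefore gives, roughly,
\[
\frac1{Q^{n-1}}\sum_{q\asymp Q}\sum_{\pi\in\cF_q(T)}\Big|\sum_{k\asymp Q^x}\frac{\lambda_{\Pi\times\pi}(k)}{\sqrt k}\Big|^2\ \lesssim\ \int_{R(\Q)\backslash R(\A)^1}|\phi(rt)|^2\,dr,
\]
where $t$ is a real diagonal matrix depending on $Q$ and $x$. This matrix expands the Heisenberg group exactly when $1<x<n-1$. The orbit then equidistributes, and the right-hand side tends to $\|\phi\|^2$. The error term saves a power of $Q$, which leaves room to insert a mollifier and to pass slightly beyond both endpoints. Summing the norms of Fourier--Jacobi coefficients by an integral of $|\phi|^2$ is an idea of Kohnen and Skoruppa \cite{KS}, for Siegel modular forms.

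Non-vanishing would normally also require a first moment, and hence cancellation among the root numbers of $\Pi\times\pi$. Theorem~\ref{thm2} avoids this. The root number of $\Pi\times\pi\otimes\eta$ is the product of a factor independent of $\eta$ and a factor depending only on $\eta$ and $q$. The first factor disappears on taking absolute values, and the $J$ twists are nearly orthogonal. Damping the dual sum by an average over characters is familiar from \cite{Ro,LRS}; here boundedly many characters suffice.

Our forms $\pi$ have varying level and are in general not self-dual, so Theorem~\ref{thm3} does not contain the level one result of \cite{BLM}. The method does not reach $m\le n-3$. We have not computed $c$.

\section{Automorphic toolbox}\label{sec2}

Put $G=\GL(n)$, $H=\GL(m)$ and $\Lambda=\log Q$, and take $Q$ large. Let $\psi$ be the standard character of $\Q\backslash\A$, extended as usual to the upper unitriangular group $N_r\subset\GL(r)$. Write $N=N_m$ and $e=(0,\dots,0,1)\in\Q^m$. Let $\R_+$ denote the positive real scalar matrices. We give $[H]=H(\Q)\R_+\backslash H(\A)$ its probability measure and identify it with $H(\Q)\backslash H(\A)^1$; the same applies to $[G]$. The groups $\GL(r,\Z_p)$ and $N_r(\Z_p)$ have volume one.

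From now on $\ell$ is either $1$ or a prime outside $S$, $\eta$ is an even primitive character modulo $\ell$, and $q\in\cQ$ is prime to $\ell$. Implied constants may depend on $\Pi,S,\tau_p,T$ and on fixed test functions. \emph{Dependence on $\ell$ is always displayed}, except that $o(1)$ refers to $Q\to\infty$ with $\ell$ fixed, uniformly in $q$. The letter $C$ denotes constants depending only on $\Pi$.

For the analytic continuation, functional equation and polynomial growth of Rankin--Selberg $L$-functions see \cite{Co}. By \cite{LRS,MS}, all local standard $L$-factors of a unitary cuspidal representation of $\GL(r)$, $r\le n$, are holomorphic in $\Re s>1/2-\vartheta$.

\subsection{Formal Dirichlet series}
An \emph{index} is a sequence $\bk=(k_1,k_2,\dots)$ of positive integers prime to $S$, with $k_{i+1}\mid k_i$ and $k_i=1$ for large $i$. Put $|\bk|=\prod k_i$. The $p$-adic valuations of the $k_i$ form a partition $\lambda_p$. Take an infinite set of variables $x_p$ for each $p\notin S$, and let $\sS_\bk=\prod_ps_{\lambda_p}(x_p)$ be the product of Schur functions. A \emph{series} is a formal sum $\sD=\sum c(\bk)\sS_\bk$. Series form a ring, graded multiplicatively by $|\bk|$. The \emph{length} of $\sD$ is the supremum of the $|\bk|$ that occur. For $z\in\mathbb C$ and $V\in C_c^\infty(\R)$ put
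\[
\sD[z]=\sum c(\bk)|\bk|^{-z}\sS_\bk,\qquad \sD^V=\sum c(\bk)V\Big(\frac{\log|\bk|}\Lambda\Big)\sS_\bk.
\]
Write $V(x)=\int\widehat V(t)e^{-(1+it)x}dt$, where $\widehat V$ is a Schwartz function. Then
\begin{equation}\label{cutoff}
\sD^V=\int_\R\widehat V(t)\,\sD\Big[\frac{1+it}\Lambda\Big]dt,\qquad\int_\R\widehat V(t)\,dt=V(0).
\end{equation}

Let $A_\pi(\bk)$ be the value of $\sS_\bk$ when $x_p$ is replaced by the inverse roots of $L(s,\pi_p)$, followed by zeros. Put $\sD(\pi)=\sum c(\bk)A_\pi(\bk)$. If $\pi\in\cF_q$ and $p\mid q$, then $\pi_p$ is induced from one ramified and $m-1$ unramified characters. So $A_\pi(\bk)=0$ unless $\bk$ is \emph{admissible}, meaning that $k_{m+1}=1$ and $(k_m,q)=1$. We use two $\ell^2$ inner products on coefficients:
\[
\langle\cdot,\cdot\rangle_q\ \text{ sums over admissible indices},\qquad
\langle\cdot,\cdot\rangle_+\ \text{ sums over indices with }k_{m+2}=1.
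\]

Let $\alpha_i(p)$ be the Satake parameters of $\Pi$, and put $b_j(p)=p^{-j/2}\sum_i\alpha_i(p)^j$, so that $|b_j(p)|\le np^{-j\vartheta}$. By Cauchy's identity,
\begin{equation}\label{Leta}
\sL_\eta:=\sum_\bk\frac{\eta(|\bk|)A_\Pi(\bk)}{|\bk|^{1/2}}\sS_\bk=\prod_{p\notin S}\exp\Big(\sum_{j\ge1}\frac{\eta(p)^jb_j(p)}j\sum_{x\in x_p}x^j\Big).
\end{equation}
As the primes outside $S$ are large, all coefficients of $\sL_\eta$ and $\sL_\eta^{-1}$ have modulus at most $1$, and $|A_\pi(\bk)|\le|\bk|^{1/2}$. For $\pi\in\cF_q$ and $\Re s\ge3$ we have $\sL_\eta[s](\pi)=L(1/2+s,\Pi\times\pi\otimes\eta)$, because the Euler factors at $S$ and at $\ell$ are trivial.

\subsection{Whittaker functions}
Let $\Delta_r$ be the modulus character of the Borel subgroup of $\GL(r)$. We embed $\GL(r-1)$ in $\GL(r)$ as the upper left block, and use three standard facts.

\smallskip
(W1) The normalized spherical Whittaker function of an unramified generic representation of $\GL(r,\Q_p)$ takes the value $\Delta_r(p^\lambda)^{1/2}s_\lambda(\alpha)$ at $p^\lambda$ for dominant $\lambda$, where $\alpha$ is the set of inverse roots of the $L$-factor \cite{Sn}. The same formula holds for the newvector of a ramified generic representation when $\lambda_r=0$ \cite{Ma,Mi}.

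(W2) Over $\Q_p$ or $\R$, every smooth $(N_{r-1},\psi)$-equivariant function on $\GL(r-1)$ with compact support modulo $N_{r-1}$ is the restriction of a unique smooth vector in the Whittaker model of a given irreducible unitary generic representation of $\GL(r)$. See \cite{GK}, \cite{JS} and \cite[Proposition 5]{Ja}.

(W3) If $\phi$ is a smooth vector in a unitary cuspidal representation of $\GL(r,\A)$, with Whittaker function $W_\phi$, then by \cite[\S4]{JS}
\[
\|\phi\|^2=c_r\lim_{z\to0^+}z\int_{N_{r-1}(\A)\backslash\GL(r-1,\A)}|W_\phi(g)|^2|\det g|^z\,dg,
\]
where $c_r>0$ depends only on the measures.

\smallskip
For an index with $k_{r+1}=1$ we also write $\bk$ for $\diag(k_1,\dots,k_r)$. On $\GL(r)$ of the finite adeles outside $S$, let $\omega_\bk^{(r)}$ be the spherical $(N_r,\psi)$-equivariant function supported on the double coset of $\bk$, with value $\Delta_r(\bk)^{1/2}$ at $\bk$. These functions are orthonormal.

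\subsection{Poincar\'e series}
Fix a non-zero smooth $(N(\R),\psi)$-equivariant function $f_\infty$ on $H(\R)/\R_+\mathrm O(m)$, compactly supported modulo $N(\R)$. For $p\in S$ let $f_p\ne0$ be a Whittaker function of $\widetilde\tau_p$ multiplied by the indicator function of $|\det h|_p=1$. It is compactly supported modulo $N(\Q_p)$. For $\sD=\sum c(\bk)\sS_\bk$ of finite length define functions on $H(\A)$ by
\[
g_\sD=f_\infty\prod_{p\in S}f_p\cdot\sum_{k_{m+1}=1}c(\bk)\omega_\bk^{(m)},\qquad
f_\sD(h)=g_\sD(h)\,\mathbf 1_{eh\equiv e\ (\mathrm{mod}\ q)}.
\]
The congruence makes sense because the row $eh$ is integral at the primes outside $S$ on the support of $g_\sD$. It removes the indices that are not admissible. Write $f_\bk$ when $\sD=\sS_\bk$. For admissible $\bk$ the $f_\bk$ are orthogonal on $N(\A)\R_+\backslash H(\A)$, and $\|f_\bk\|^2=\|f_1\|^2\asymp Q^{-m}$. Put
\[
P_\sD(h)=\sum_{\gamma\in N(\Q)\backslash H(\Q)}f_\sD(\gamma h).
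\]

For $c$ prime to $q$ let $z_c$ be the scalar matrix equal to $c$ at the primes dividing $q$ and to $1$ elsewhere. Put
\begin{equation}\label{kappa}
\kappa(c)=\prod_{p\mid q}\Big(\mathbf 1_{c\equiv1\,(p)}-\frac1{p-1}\Big),\quad\text{so that}\quad\kappa(1)\asymp1,\quad\kappa(c)\ll\frac{(c-1,q)}q.
\end{equation}
The operator $\pr F(h)=\sum_{c\in(\Z/q)^\times}\kappa(c)F(hz_c)$ is the orthogonal projection onto the central characters that are ramified at every $p\mid q$.

By the choice of $f_p$, the function $\pr P_\sD$ is cuspidal and lies in the sum of the complex conjugate spaces $\overline\pi$, $\pi\in\cF_q$. Its components are newvectors at the primes outside $S$. Unfolding and (W1) show that its component in $\overline\pi$ is $\sD(\pi)$ times that of $\pr P_1$. Let $\mu_q(\pi)$ be the proportion of $\|\pr P_1\|^2$ carried by $\overline\pi$. Then $\mu_q$ is a probability measure on $\cF_q$, and
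\begin{equation}\label{spectral}
\int\sD_1(\pi)\overline{\sD_2(\pi)}\,d\mu_q=\frac{\langle\pr P_{\sD_1},P_{\sD_2}\rangle}{\|\pr P_1\|^2}.
\end{equation}
The next lemma shows in particular that the denominator is not zero.

\begin{lemma}\label{lem:short}
We have $\|\pr P_1\|^2\asymp Q^{-m}$. There is $c_0>0$ such that, if $\sD_1,\sD_2$ have length at most $c_0Q$, then
\[
\int\sD_1(\pi)\overline{\sD_2(\pi)}\,d\mu_q=\langle\sD_1,\sD_2\rangle_q+O\big(Q^{-1/3}\|\sD_1\|_q\|\sD_2\|_q\big).
\]
\end{lemma}

\begin{proof}
Let $\bk,\bk'$ be admissible, with $|\bk|\le|\bk'|\le c_0Q$. Unfolding gives
\[
\langle\pr P_\bk,P_{\bk'}\rangle=\sum_c\kappa(c)\int_{N(\Q)\R_+\backslash H(\A)}\sum_\gamma f_\bk(\gamma hz_c)\overline{f_{\bk'}(h)}\,dh.
\]
We claim that only $\gamma$ with $e\gamma\in\Q^\times e$ contribute. Suppose that a term is non-zero, and normalize $|\det h_\infty|=1$. The product formula gives $|\det\gamma|_\infty=|\bk|/|\bk'|\le1$. So the rows $eh$ and $e\gamma h$ are bounded at $\infty$ and at $S$. They are integral at the other primes and proportional modulo $q$. Hence the height of $(e\wedge e\gamma)h$, that is, the product of its local maximum norms, is $O(1/q)$.

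On the other hand $h=u\bk'h_0$, with $u\in N(\A)$, with $\bk'$ placed at the primes outside $S$, and with $h_0$ in a fixed compact set. If $e\wedge e\gamma\ne0$, its lexicographically first non-zero coordinate is rational and is unchanged by $u$. So the height is $\gg1/|\bk'|$. For small $c_0$ this is a contradiction, and the claim follows.

Thus $\gamma=r\gamma'$ with $r\in\Q^\times$ and $e\gamma'=e$. Integration over $N(\Q)\backslash N(\A)$, one column at a time from the right, leaves only $\gamma'\in N(\Q)$. We obtain
\[
\sum_c\kappa(c)\sum_{r\in\Q^\times}\int_{N(\A)\R_+\backslash H(\A)}f_\bk(rhz_c)\overline{f_{\bk'}(h)}\,dh.
\]
Each integral is at most $\|f_1\|^2$ in modulus. It vanishes unless $rc\equiv1\pmod q$ and $\bk=|r|\bk'$ as $m\times m$ matrices. The term $r=1$ is $\kappa(1)\|f_1\|^2\mathbf 1_{\bk=\bk'}$. In the other terms $r=\pm k_m/k'_m$, and $\bk'$ is determined by $\bk$ and $k'_m\le Q^{1/2}$. By \eqref{kappa}, these terms form a Hermitian matrix whose absolute row sums are
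\[
\ll\|f_1\|^2\sum_{1\le d\le2Q^{1/2}}\frac{(d,q)}q\ll Q^{-1/3}\|f_1\|^2.
\]
The lemma follows from Schur's test and \eqref{spectral}.
\end{proof}

\begin{lemma}\label{lem:weights}
Given $T$, there is a finite set of functions $f_\infty$ such that every $\pi\in\cF_q(T)$ satisfies $\mu_q(\pi)\gg Q^{-m}/L(1,\pi,\Ad)$ for one of them.
\end{lemma}

\begin{proof}
The completed spherical Whittaker function $W_\nu$ on $H(\R)$ is not identically zero and depends continuously on $\nu$. By compactness there are finitely many $f_\infty$ such that each unitary $\nu$ in our range has $|\langle f_\infty,W_\nu\rangle|\gg1$ for one of them. The norm of $W_\nu$ on $N_{m-1}(\R)\backslash\GL(m-1,\R)$ is bounded in this range, by Stade's formula \cite{St}.

Take $\phi\in\overline\pi$ whose Whittaker function is $W_\nu$ at infinity, agrees with $f_p$ on $|\det h|_p=1$ for $p\in S$, and is the normalized newvector elsewhere. Then $|\langle\pr P_1,\phi\rangle|\gg Q^{-m}$. By (W1) and Cauchy's identity, the local integral in (W3) at $p\notin S$ is at most $L(1+z,\pi_p\times\widetilde\pi_p)$. Hence $\|\phi\|^2\ll L(1,\pi,\Ad)$, and the lemma follows from Lemma~\ref{lem:short}.
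\end{proof}

It therefore suffices to prove Theorems~\ref{thm1} and~\ref{thm2} with $Q^m\mu_q(\pi)$ in place of $1/L(1,\pi,\Ad)$, for an arbitrary fixed $f_\infty$.

\section{Fourier--Jacobi coefficients and long sums}\label{sec3}

\subsection{Equidistribution}
Let $R\subset G$ be the group of matrices
\[
\begin{pmatrix}h&0&*\\ *&1&*\\0&0&1\end{pmatrix},\qquad h\in H.
\]
Its unipotent radical $U_R$ is a Heisenberg group. Let $[R]$ be the quotient by $R(\Q)$ of the elements of $R(\A)$ with $|\det h|=1$, with its probability measure. For a function $F$ on $G(\Q)\backslash G(\A)$ let $\mathcal S(F)$ be the largest supremum norm of its derivatives, in a fixed basis of $\mathfrak{sl}_n(\R)$, up to a sufficiently large order depending on $n$.

\begin{lemma}\label{lem:equi}
There is $\beta=\beta(n)>0$ with the following property. Let $F$ be a smooth function on $[G]$, right invariant under a principal congruence subgroup $K'$ of level at most $D$. Let
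\begin{equation}\label{tdef}
t=\diag(yI_m,Q^{-1},1)\in G(\R),\qquad (DQ)^{-1}\le y\le D.
\end{equation}
Then
\[
\int_{[R]}F(xt)\,dx=\int_{[G]}F+O\big(D^CQ^{-\beta}\mathcal S(F)\big).
\]
\end{lemma}

\begin{proof}
We use the thickening argument of Margulis; compare \cite{KM}. By strong approximation, the $\SL(n,\R)$-orbits on $[G]/K'$ are the fibres of the determinant map to $\Q^\times\R_+\backslash\A^\times/\det K'$. Each is the quotient of $\SL(n,\R)$ by a subgroup of $\SL(n,\Z)$ of index at most $D^{n^2}$. Let $F_0(x)$ be the mean of $F$ on the orbit of $x$. The determinant sends the measure on $[R]$ to Haar measure, so $\int_{[R]}F_0=\int_{[G]}F$.

Let $E\ge1$. By reduction theory for $H$, outside a set of measure $O(E^{-\beta_1})$, with $\beta_1=\beta_1(n)>0$, every $x\in[R]$ has a representative in $g_\infty G(\widehat\Z)$ with $\|g_\infty^{\pm1}\|\le E$. Fix such an $x$.

Let $\theta$ be a fixed smooth probability density supported near the identity of $\SL(m,\R)\ltimes U_R(\R)$. A complement $\mathfrak b$ to the Lie algebra of this group in $\mathfrak{sl}_n(\R)$ is spanned by two diagonal matrices and the root spaces opposite to $U_R$. The eigenvalues of $\Ad(t^{-1})$ on $\mathfrak b$ are $1$, $y$, $(yQ)^{-1}$ and $Q^{-1}$, all at most $D$. Multiply $\theta$ on the right by a smooth probability density on the ball of radius $\asymp(DE)^{-1}$ in $\exp\mathfrak b$. This gives a probability density $\Theta$ near the identity of $\SL(n,\R)$, with
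\[
\int F(xrt)\theta(r)\,dr=\int_{\SL(n,\R)}F(xgt)\Theta(g)\,dg+O(E^{-1}\mathcal S(F)).
\]
The map $g\mapsto xg$ has multiplicity $O(E^C)$ on the support of $\Theta$. So the image of $\Theta$ is a probability density on the orbit of $x$ whose Sobolev norms of the required order are $O((DE)^C)$. For $n\ge3$, smooth matrix coefficients of unitary representations of $\SL(n,\R)$ without invariant vectors decay at a uniform polynomial rate \cite{Oh}. One root takes the value $Q$ at $t$. Hence the last integral is
\[
F_0(x)+O\big((DE)^CQ^{-\beta_2}\mathcal S(F)\big),\qquad\beta_2=\beta_2(n)>0.
\]
Now integrate over $x$, use the invariance of the measure on $[R]$ under $x\mapsto xr$, and take $E$ to be a small power of $Q$.
\end{proof}

\subsection{The mean square of a long sum}

\begin{proposition}\label{prop:long}
There is $\delta=\delta(\Pi)\in(0,1/10)$ with the following property. Let $w$ be a fixed smooth function supported in an interval
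\[
[x_0,x_0+\delta]\subset[1-2\delta,\,n-1+2\delta].
\]
For each $\eta$ modulo $\ell$ let $\mathsf B_\eta$ be a series of length at most $Q^\delta$, supported on indices prime to $\ell$, with coefficients of modulus at most $1$. Put $\sD=\sum_\eta(\sL_\eta\mathsf B_\eta)^w$. Then
\[
\frac1Q\sum_{\substack{q\in\cQ\\(q,\ell)=1}}\int|\sD(\pi)|^2d\mu_q\ll\Lambda\sum_\eta\limsup_{z\to0^+}z\,\big\|(\sL_\eta\mathsf B_\eta)[z]\big\|_+^2+o(1).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: additive twists.} For a row $v\in(\Z/q)^m$ let $P_v$ be the Poincar\'e series of $g_\sD(h)\mathbf 1_{eh\equiv v}$, so that $P_e=P_\sD$. For a column $b\in(\Z/q)^m$ let $P^b$ be the Poincar\'e series of
\[
g_\sD(h)\prod_{p\mid q}\psi_p(eh_pb/q).
\]
By Parseval's identity on $(\Z/q)^m$,
\[
\sum_v\|\pr P_v\|^2=q^{-m}\sum_b\|\pr P^b\|^2.
\]
If $b\equiv0$ modulo some $p\mid q$, then $P^b$ is $H(\Z_p)$-invariant, and so $\pr P^b=0$. The group $\prod_{p\mid q}H(\Z_p)$ permutes the primitive $v$ transitively, and likewise the primitive $b$. Hence $\|\pr P_\sD\|^2\le q^{-m}\|P^b\|^2$ for every primitive $b$. By \eqref{spectral} and Lemma~\ref{lem:short},
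\begin{equation}\label{additive}
\int|\sD(\pi)|^2d\mu_q\ll\|P_q^{\mathrm{add}}\|^2,\qquad\text{where }P_q^{\mathrm{add}}=P^b\text{ with }b=-e^{\mathsf T}.
\end{equation}

\emph{Step 2: a cusp form on $G$.} Put
\[
g(h,\xi,a)=\begin{pmatrix}h&0\\\xi&a\end{pmatrix}\in\GL(m+1).
\]
Over a local field, these matrices with $h\in N\backslash H$ parametrize an open dense subset of $N_{m+1}\backslash\GL(m+1)$. The invariant measure there is proportional to $|a\det h|^{-1}dh\,d\xi\,da$. Fix $u\in C_c^\infty(\R^m\times\R^\times)$ equal to $1$ on $[0,1]^m\times[1,2]$. Define $\psi$-equivariant functions, supported on this open set, by
\begin{align*}
F_\infty(g(h,\xi,a))&=f_\infty(h)\,u(\xi,a)\,w\Big(x_0+\frac{\log|a\det h|}\Lambda\Big),\\
F_p(g(h,\xi,a))&=f_p(h)\,\mathbf 1_{\Z_p^m}(\xi)\,\mathbf 1_{\Z_p^\times}(a)\qquad(p\in S\text{ or }p=\ell).
\end{align*}
Here $f_\ell$ is the local component of $\omega_1^{(m)}$ at $\ell$.

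By (W2) there is $\phi_\eta^0\in\Pi\otimes\eta$ whose local Whittaker functions restrict to $|\det|^{1/2}F_v$ at these places, and are normalized and spherical at all others. By (W1), the product of the latter restricts to $\sum c(\bk)\omega_\bk^{(m+1)}$, where $c(\bk)$ are the coefficients of $\sL_\eta$ and the factor at $\ell$ is omitted.

Again by (W1), for each index $\mathbf d$ with $d_{m+2}=1$ there is a spherical Hecke operator $\mathcal T_{\mathbf d}$ of $\GL(m+1)$ which acts on such sums as multiplication by $\sS_{\mathbf d}$. It is a combination of $O(|\mathbf d|^C)$ right translations with coefficients $O(|\mathbf d|^C)$. The translating matrices and their inverses have denominators dividing $|\mathbf d|$. Writing $\mathsf B_\eta=\sum B_\eta(\mathbf d)\sS_{\mathbf d}$, put
\[
\phi_\eta=\sum_{d_{m+2}=1}B_\eta(\mathbf d)\mathcal T_{\mathbf d}\phi_\eta^0,\qquad\phi=\sum_\eta\phi_\eta.
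\]
Passing from $\phi^0_\eta$ to $\phi_\eta$ replaces $\sL_\eta$ by $\sL_\eta\mathsf B_\eta$.

The representations $\Pi\otimes\eta$ are mutually orthogonal on $[G]$, as their components at $\ell$ show. In (W3), the archimedean integral for $\phi_\eta$ at $z=0$ is $O(\Lambda)$, and the integrals at $S$ and $\ell$ are $O(1)$. Therefore
\begin{equation}\label{norm}
\|\phi\|^2=\sum_\eta\|\phi_\eta\|^2\ll\Lambda\sum_\eta\limsup_{z\to0^+}z\,\big\|(\sL_\eta\mathsf B_\eta)[z]\big\|_+^2.
\end{equation}

\emph{Step 3: Parseval on the Heisenberg group.} Let $t$ be as in \eqref{tdef}, with $y^m=Q^{1-x_0}$. Then $Q^{-1-\delta}\le y\le Q^\delta$. In the matrices below, $y$ and $Q$ are placed at the real place only.

Expand $\phi$ along the last column. For $g\in\GL(m+1,\A)$, the Fourier coefficient attached to the row $(\xi_0,a)\in\Q^m\times\Q^\times$ is
\[
\sum_{\gamma\in N(\Q)\backslash H(\Q)}W_\phi\big(g(\gamma,\xi_0,a)\,g\big),
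\]
by the Whittaker expansion of a cusp form. We take $g=g(hy,\xi_1hy,Q^{-1})$, with $\xi_1\in(\Q\backslash\A)^m$ and $h\in H(\Q)\backslash H(\A)^1$. Apply Parseval's identity and discard the rows with $a=0$. The sum over $\xi_0$ and the integral over $\xi_1$ combine into an integral over $\xi=(\xi_0+a\xi_1)hy\in\A^m$, with Jacobian $y^{-m}$. Thus
\begin{equation}\label{parseval}
\int_{[R]}|\phi(xt)|^2dx\ge y^{-m}\sum_{a\in\Q^\times}\int_{\A^m}\int_{[H]}\Big|\sum_\gamma W_\phi\big(g(\gamma hy,\xi,a/Q)\big)\Big|^2dh\,d\xi.
\end{equation}
We keep only $a=q\in\cQ$ prime to $\ell$, and only those $\xi\in[0,1]^m\times\widehat\Z^m$ that are primitive at each $p\mid q$. These $\xi$ have measure $\gg1$.

The argument of $W_\phi$ has determinant of adelic norm $Q^{-x_0}$. So we extract the factor $Q^{-x_0/2}$ and evaluate $|\det|^{-1/2}W_\phi$ place by place.

At $p\in S$ and $p=\ell$ we obtain $f_p$. At any other $p\nmid q$ we may replace $(\xi,q)$ by $(0,1)$, by right invariance under $\GL(m+1,\Z_p)$. Moreover, $|\det|^{-1/2}\omega_\bk^{(m+1)}$ restricts on $H$ to $\omega_\bk^{(m)}$ if $k_{m+1}=1$, and to zero otherwise.

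At $p\mid q$, a right translation of $h$ by $H(\Z_p)$ reduces us to $\xi=e$. Subtract $q$ times the $m$-th column from the last one, and then interchange these two columns. This gives
\[
\begin{pmatrix}h&0\\e&q\end{pmatrix}\in\begin{pmatrix}I_m&he^{\mathsf T}\\0&1\end{pmatrix}\begin{pmatrix}h'&0\\0&1\end{pmatrix}\GL(m+1,\Z_p),\qquad h'=h\diag(1,\dots,1,-q).
\]
The unipotent factor contributes $\psi_p(ehe^{\mathsf T})=\psi_p(-eh'e^{\mathsf T}/q)$, which is the additive twist of Step 1.

Finally, in the term with index $\bk$ the finite part of the determinant has norm $1/|\bk|$. So its real component has modulus $|\bk|Q^{-x_0}$, and $F_\infty$ equals $f_\infty\cdot w(\log|\bk|/\Lambda)$.

Altogether, the sum over $\gamma$ in \eqref{parseval} is $Q^{-x_0/2}$ times a right translate of $P_q^{\mathrm{add}}$. Since $y^{-m}Q^{-x_0}=Q^{-1}$, we conclude that
\begin{equation}\label{FJ}
\frac1Q\sum_q\|P_q^{\mathrm{add}}\|^2\ll\int_{[R]}|\phi(xt)|^2dx.
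\end{equation}

\emph{Step 4: equidistribution.} We first show that $\mathcal S(\phi_\eta^0)\ll_\ell Q^{C\delta}$. Split $|\det|^{1/2}F_\infty$ smoothly into $O(\Lambda)$ pieces on which $|a\det h|\asymp Y$, where $1\le Y\le Q^\delta$. Each piece is the right translate by $\diag(Y^{-1/m}I_m,1)$ of a function supported in a fixed compact set modulo $N_{m+1}(\R)$, whose derivatives of order $j$ are $O_j(Y^{j+1})$. By the closed graph theorem, the map given by (W2) from such functions to smooth vectors of $\Pi_\infty$ is continuous. For a fixed finite component, $\mathcal S$ is a continuous seminorm on these vectors, because cusp forms are bounded. The finite component of $\phi_\eta^0\otimes\overline\eta\in\Pi$ does not depend on $Q$, and by irreducibility it is a finite combination of translates of one fixed vector. This proves the bound, with $C$ independent of $\ell$ and $\delta$.

Now $|\phi|^2$ is a sum of $O_\ell(Q^{C\delta})$ functions $\mathcal T_{\mathbf d}\phi_\eta^0\cdot\overline{\mathcal T_{\mathbf d'}\phi_{\eta'}^0}$ with bounded coefficients. Each of them has level and $\mathcal S$-norm $O_\ell(Q^{C\delta})$. Applying Lemma~\ref{lem:equi} to each term gives
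\[
\int_{[R]}|\phi(xt)|^2dx=\|\phi\|^2+O_\ell(Q^{C\delta-\beta}).
\]
Choose $\delta$ with $C\delta<\beta$. The proposition follows from \eqref{additive}, \eqref{norm} and \eqref{FJ}.
\end{proof}

\section{Interlude: Euler products}\label{sec4}

This section estimates the coefficient norms that appear in Lemma~\ref{lem:short} and Proposition~\ref{prop:long}, without assuming the Ramanujan conjecture. For a character $\chi$ modulo $\ell$ put
\[
Z_\chi(s)=\exp\Big(\sum_{p\notin S}\sum_{j\ge1}\frac{\chi(p)^j|b_j(p)|^2}{jp^{js}}\Big).
\]
This is $L(1+s,\Pi\times\widetilde\Pi\otimes\chi)$ without its factors at $S$ and $\ell$. The double sum converges absolutely for $\Re s>0$ \cite{JS}. For the principal character $\chi_0$ there is a simple pole at $s=0$. Otherwise $\Pi\otimes\chi\not\simeq\Pi$, so $Z_\chi$ is holomorphic and non-zero at $0$ \cite{Sh}. It follows that, for $\Re s\ge1/\Lambda$,
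\begin{equation}\label{Zbounds}
\begin{gathered}
Z_\chi(s)^{\pm1}\ll\Lambda,\qquad Z_{\chi_0}(s)^{-1}\ll\Lambda^{-1}(1+\Lambda|s|)^2,\\
Z_\chi(s)^{\pm1}\ll_\ell1+\Lambda|s|\quad(\chi\ne\chi_0).
\end{gathered}
\end{equation}
Indeed, the first bound holds because $|Z_\chi(s)|^{\pm1}\le Z_{\chi_0}(1/\Lambda)$. The other two are clear in a fixed neighbourhood of $0$, and outside it they follow from the first.

\begin{lemma}\label{lem:ratio}
Let $\eta_1,\dots,\eta_4$ be characters modulo $\ell$, let $\Re z_i>0$, and put $Z_{ik}=Z_{\eta_i\overline\eta_k}(z_i+\overline z_k)$. For both $\langle\cdot,\cdot\rangle_q$ and $\langle\cdot,\cdot\rangle_+$, the series below have finite norm, and
\[
\Big\langle\frac{\sL_{\eta_1}[z_1]}{\sL_{\eta_2}[z_2]},\frac{\sL_{\eta_3}[z_3]}{\sL_{\eta_4}[z_4]}\Big\rangle=\mathfrak e\,\frac{Z_{13}Z_{24}}{Z_{14}Z_{23}},\qquad\mathfrak e\ll1.
\]
If $\eta_1=\eta_2$ and $\eta_3=\eta_4$, then $\mathfrak e\to1$ as all $z_i\to0$, uniformly in $q$.
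\end{lemma}

\begin{proof}
Put $\varepsilon_p=\sum_j|b_j(p)|/j\ll p^{-\vartheta}$. We first show that
\begin{equation}\label{summable}
\sum_{p\notin S}\Big(\varepsilon_p^3+\sum_{j>m}|b_j(p)|^2\Big)<\infty.
\end{equation}
We have $\varepsilon_p^2\ll p^{-2}+\sum_{j\le1/\vartheta}|b_j(p)|^2$. So $\sum_p\varepsilon_p^2p^{-\sigma}$ converges for every $\sigma>0$, and hence so does $\sum_p\varepsilon_p^{2+\sigma}$.

Let $e_j$ be the elementary symmetric functions of the $\alpha_i(p)$. Then $\max_i|\alpha_i(p)|\le2\max_j|e_j|^{1/j}$, and unitarity gives $|e_{n-j}|=|e_j|$. By Newton's identities and the inequality $n/2\le m$,
\[
p^{-1/2}\max_i|\alpha_i(p)|\ll p^{-1/2}+\max_{j\le n/2}|b_j(p)|^{1/j}\ll p^{-1/2}+\varepsilon_p^{1/m}.
\]
The left-hand side is also at most $p^{-\vartheta}$. Hence $\sum_{j>m}|b_j(p)|^2\ll p^{-3}+\varepsilon_p^{2+2/m}$, and \eqref{summable} follows.

The coefficients of our series are multiplicative, and Schur polynomials in $r$ variables are orthonormal on $\mathrm U(r)$. By \eqref{Leta}, the inner product is therefore the product over $p\notin S$ of
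\[
I_p=\int_{\mathrm U(r)}\exp\Big(\sum_j\frac{u_j\tr U^j+\overline{v_j\tr U^j}}j\Big)dU.
\]
Here $u_j=b_j(p)\big(\eta_1(p)^jp^{-jz_1}-\eta_2(p)^jp^{-jz_2}\big)$, and $v_j$ is defined in the same way from the indices $3,4$. For $\langle\cdot,\cdot\rangle_+$ we have $r=m+1$. For $\langle\cdot,\cdot\rangle_q$ we have $r=m$ if $p\nmid q$ and $r=m-1$ if $p\mid q$.

The exponent is $O(\varepsilon_p)$ and has mean zero. Also $\int\tr U^j\,\overline{\tr U^k}\,dU=\min(j,r)\mathbf 1_{j=k}$, while $\tr U^j\tr U^k$ has mean zero. Taylor's formula gives
\[
\log I_p=\sum_j\frac{u_j\overline v_j}j+O\Big(\varepsilon_p^3+\sum_{j>r}|b_j(p)|^2\Big).
\]
The main terms add up to $\log(Z_{13}Z_{24}/Z_{14}Z_{23})$. The errors at $p\nmid q$ are summable by \eqref{summable}. Those at $p\mid q$ are $O(p^{-2\vartheta})$, and $\sum_{p\mid q,\,p>P}p^{-2\vartheta}\le P^{-\vartheta}$. This proves the formula; applied to a series paired with itself, it also justifies the convergence.

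In the last assertion the tails of the error sum are uniformly small, and $u_j,v_j\to0$ for each fixed $p$. So $\mathfrak e\to1$.
\end{proof}

Let $\delta$ be as in Proposition~\ref{prop:long}. Fix a smooth $\rho:\R\to[0,1]$ supported in $[-1,\delta/8]$ with $\rho(0)=1$, and define
\begin{equation}\label{mollifier}
\sM_\eta=(\sL_\eta^{-1})^\rho.
\end{equation}
We treat the cutoffs by \eqref{cutoff}, as is done for smooth sieve weights in \cite[Appendix D]{GT}.

\begin{lemma}\label{lem:norms}
Let $\ell$ be prime and $\eta,\eta'\in\cE_\ell$. Fix $V_0,V_1\in C_c^\infty(\R)$ with $V_0(0)=1$.
\begin{enumerate}
\item[(a)] $\big\|J^{-1}\sum_\eta(\sL_\eta\sM_\eta)^{V_0}-1\big\|_q^2\ll J^{-1}+o(1)$.
\item[(b)] $\limsup_{z\to0^+}z\,\|(\sL_\eta\sM_\eta)[z]\|_+^2\ll\Lambda^{-1}$.
\item[(c)] Let $s=(1/2+it)/\Lambda$ and $\sD_{\eta,\eta'}=\sL_\eta^{V_1}[\overline s]\,\sM_{\eta'}[-s]$. Then $\|\sD_{\eta,\eta'}\|_q\ll\Lambda^2$ and
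\[
\langle\sD_{\eta',\eta},\sD_{\eta,\eta'}\rangle_q\ll(1+|t|)^6\big(\mathbf 1_{\eta=\eta'}+O_\ell(\Lambda^{-2})\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\zeta_i=(1+it_i)/\Lambda$.

(a) By \eqref{cutoff},
\[
(\sL_\eta\sM_\eta)^{V_0}=\iint\widehat V_0(t_1)\widehat\rho(t_2)\frac{\sL_\eta[\zeta_1]}{\sL_\eta[\zeta_1+\zeta_2]}\,dt_1\,dt_2.
\]
Pair this with the same expression for $\eta'$, and apply Lemma~\ref{lem:ratio}. All four factors $Z_{ik}$ have the character $\eta\overline\eta'$. If $\eta=\eta'$, then by \eqref{Zbounds} their quotient is bounded by a fixed polynomial in the $t_i$, so the inner product is $O(1)$. If $\eta\ne\eta'$, there is such a polynomial bound depending on $\ell$, and the quotient and $\mathfrak e$ tend to $1$ for fixed $t_i$. By dominated convergence the inner product is $1+o(1)$. Each series has constant term $1$, so the series $(\sL_\eta\sM_\eta)^{V_0}-1$ have bounded norms and mutual inner products $o(1)$.

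(b) We have $(\sL_\eta\sM_\eta)[z]=\int\widehat\rho(t_1)\,\sL_\eta[z]/\sL_\eta[z+\zeta_1]\,dt_1$. For $0<z\le1/\Lambda$ the quotient has squared norm
\[
\ll\frac{Z_{\chi_0}(2z)Z_{\chi_0}(2z+2/\Lambda)}{|Z_{\chi_0}(2z+\zeta_1)|^2}\ll\frac{(1+|t_1|)^4}{z\Lambda}.
\]
Now use Minkowski's inequality.

(c) Here
\[
\sD_{\eta,\eta'}=\iint\widehat V_1(t_1)\widehat\rho(t_2)\frac{\sL_\eta[\zeta_1+\overline s]}{\sL_{\eta'}[\zeta_2-s]}\,dt_1\,dt_2,
\]
and both shifts have real part at least $1/(2\Lambda)$. The first bound in \eqref{Zbounds} gives the estimate for the norm. For $\eta=\eta'$ the inner product is treated as in (a). For $\eta\ne\eta'$, the factors $Z_{13},Z_{24}$ have non-principal characters, while $Z_{14},Z_{23}$ have the principal character. So \eqref{Zbounds} gives the saving $\Lambda^{-2}$.
\end{proof}

\section{The functional equation and proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec5}

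Let $\pi\in\cF_q(T)$. The function $L(s,\Pi\times\pi\otimes\eta)$ is entire, since $m\ne n$. Its functional equation has the form
\begin{equation}\label{FE}
L(\tfrac12-s,\Pi\times\pi\otimes\eta)=\epsilon_\pi\,c_\eta\,\mathfrak q^{s}\,\Gamma_\pi(s)\,\overline{L(\tfrac12+\overline s,\Pi\times\pi\otimes\eta)}.
\end{equation}
Here $\mathfrak q=q^n\ell^{mn}\mathfrak q_S$ with $\mathfrak q_S$ fixed, and $|\epsilon_\pi|=|c_\eta|=1$. The point is that \emph{$\epsilon_\pi$ and $\Gamma_\pi$ do not depend on the character $\eta$ modulo $\ell$, while $c_\eta$ depends only on $\eta$ and $q$.}

To see this, consider the local factors. At infinity $\eta$ is trivial. For $p\in S$ or $p\mid q$, the unramified twist by $\eta_p$ multiplies the $\epsilon$-factor by $\eta(p)^{a_p}$. The conductor exponent $a_p$ is constant on $\cF_q$, and it equals $n$ for $p\mid q$. At $\ell$, the $\epsilon$-factor is $\epsilon(s,\eta_\ell)^{mn}$ times the product of the Satake parameters of $\Pi_\ell\times\pi_\ell$.

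The factor $\Gamma_\pi(s)$ is $L_\infty(1/2+s,\widetilde\Pi\times\widetilde\pi)/L_\infty(1/2-s,\Pi\times\pi)$. Because $\|\Re\nu_\pi\|\le\vartheta/2$, it is holomorphic in $\Re s>-\vartheta/2$. It grows polynomially in each strip $0\le\Re s\le\sigma$, uniformly for $\pi\in\cF_q(T)$.

Fix $V,V_0,V_1\in C_c^\infty(\R)$ such that
\[
\begin{array}{ll}
V=1\text{ on }[0,n-1+\delta],\qquad&V=0\text{ on }[n-1+2\delta,\infty),\\
V_0=1\text{ on }[0,1-2\delta],&V_0=0\text{ on }[1-\delta,\infty),\\
V_1=1\text{ on }[0,1-\delta/2],&V_1=0\text{ on }[1-\delta/4,\infty).
\end{array}
\]
On $[0,\infty)$ the difference $V-V_0$ is a finite sum of functions $w$ as in Proposition~\ref{prop:long}.

\begin{lemma}\label{lem:afe}
Let $\pi\in\cF_q(T)$. Uniformly in $\pi$,
\begin{multline*}
L(\tfrac12,\Pi\times\pi\otimes\eta)\sM_\eta(\pi)=(\sL_\eta\sM_\eta)^V(\pi)\\
+\int_\R\mathcal K_\pi(t)\,c_\eta\,\overline{\sL_\eta^{V_1}[\overline s](\pi)}\;\sM_\eta[-s](\pi)\,dt+O_\ell(Q^{-1}),
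\end{multline*}
where $s=(1/2+it)/\Lambda$. The kernel $\mathcal K_\pi$ does not depend on $\eta$, and $\mathcal K_\pi(t)\ll_A(1+|t|)^{-A}$ for all $A$ when $Q\ge\ell$. The same formula holds with $1$ in place of $\sM_\eta$.
\end{lemma}

\begin{proof}
Put $\Phi(s)=-\int_0^\infty V'(x)Q^{sx}dx$. Then $\Phi$ is entire and rapidly decreasing in vertical strips, $\Phi(0)=1$, and
\[
\Phi(-s)\ll_AQ^{-(n-1+\delta)\Re s}(1+\Lambda|s|)^{-A}\qquad(\Re s\ge0).
\]
Let $\mathcal L(s)=L(1/2+s,\Pi\times\pi\otimes\eta)\sM_\eta[s](\pi)$. Mellin inversion and a shift of the contour give
\[
(\sL_\eta\sM_\eta)^V(\pi)=\int_{(3)}\mathcal L(s)\Phi(s)\frac{ds}{2\pi is}=\mathcal L(0)-\int_{(3)}\mathcal L(-s)\Phi(-s)\frac{ds}{2\pi is}.
\]
Insert \eqref{FE} into the last integral, and move the contour to $\Re s=\sigma$ with $\sigma$ large. Replacing $\sL_\eta$ by $\sL_\eta^{V_1}$ in the dual Dirichlet series costs
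\[
\ll_{\ell,\sigma}Q^{(1-\delta)\sigma}\,Q^{\delta(\sigma+2)/8}\sum_{k>Q^{1-\delta/2}}k^{1-\sigma}\ll Q^{3-3\delta\sigma/8},
\]
which is $O_\ell(Q^{-1})$ for large $\sigma$. Then move the contour back to $\Re s=1/(2\Lambda)$. No pole is crossed. On this line $|\mathfrak q^s|\ll1$ and $|ds/s|\ll dt$. This gives the lemma, with $\mathcal K_\pi(t)=\epsilon_\pi\mathfrak q^s\Gamma_\pi(s)\Phi(-s)/(2\pi\Lambda s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Average Lemma~\ref{lem:afe} over $\eta\in\cE_\ell$ and subtract $1$. Apart from the error term we obtain a short sum, boundedly many long sums, and a dual term. We estimate the mean square of each against $Q^{-1}\sum_q\mu_q$. By positivity we may extend the range from $\cF_q(T)$ to $\cF_q$, once $\mathcal K_\pi$ has been replaced by its upper bound.

The short sum is $J^{-1}\sum_\eta(\sL_\eta\sM_\eta)^{V_0}-1$, of length at most $Q^{1-\delta}$. By Lemmas~\ref{lem:short} and~\ref{lem:norms}(a), its mean square is $O(J^{-1})+o(1)$.

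A long sum is $J^{-1}\sum_\eta(\sL_\eta\sM_\eta)^w$. We apply Proposition~\ref{prop:long} with $\mathsf B_\eta=\sM_\eta/J$. By Lemma~\ref{lem:norms}(b), the mean square is
\[
\ll\Lambda\cdot J\cdot J^{-2}\Lambda^{-1}+o(1)=J^{-1}+o(1).
\]

For the dual term we use the Cauchy--Schwarz inequality in $t$. It remains to integrate, against $(1+|t|)^{-A}dt$, the quantity
\[
\int\Big|\frac1J\sum_\eta c_\eta\overline{\sL_\eta^{V_1}[\overline s](\pi)}\,\sM_\eta[-s](\pi)\Big|^2d\mu_q
=\frac1{J^2}\sum_{\eta,\eta'}c_\eta\overline c_{\eta'}\int\sD_{\eta',\eta}(\pi)\overline{\sD_{\eta,\eta'}(\pi)}\,d\mu_q.
\]
The series $\sD_{\eta,\eta'}$ have length at most $Q^{1-\delta/8}$. By Lemmas~\ref{lem:short} and~\ref{lem:norms}(c), the right-hand side is
\[
\ll(1+|t|)^6\big(J^{-1}+O_\ell(\Lambda^{-2})\big)+Q^{-1/3}\Lambda^4.
\]
The total is $O(1/\ell)+o(1)$, and Lemma~\ref{lem:weights} completes the proof.
\end{proof}

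\begin{proof}[Proof of Theorem~\ref{thm1}]
Take $\ell=1$, write $\sL=\sL_1$, and use Lemma~\ref{lem:afe} without a mollifier. By Cauchy's identity, $\|\sL[z]\|^2\le Z_{\chi_0}(2z)\ll1/z$ for $0<z\le1$, in both norms. Taking $z=1/\Lambda$ shows that $\|\sL^{V_0}\|_q^2$ and $\|\sL^{V_1}[\overline s]\|_q^2$ are $O(\Lambda)$. So the short sum and the dual term have mean square $O(\Lambda)$ by Lemma~\ref{lem:short}. The long sums have mean square $O(\Lambda)$ by Proposition~\ref{prop:long} with $\mathsf B_1=1$. Now apply Lemma~\ref{lem:weights}.
\end{proof}

\section{Removing the weights and proof of Theorem \ref{thm3}}\label{sec6}

A good lower bound for $L(1,\pi,\Ad)$ is not known in general, because of possible exceptional zeros. We do not need one. Theorem~\ref{thm2} bounds the set of $\pi$ for which all twists vanish, so it is enough to find many $\pi$ for which $L(1,\pi,\Ad)$ is bounded from above.

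\begin{lemma}\label{lem:count}
There are constants $T$ and $B$ such that, for large $Q$ and every $q\in\cQ$,
\[
\#\{\pi\in\cF_q(T):L(1,\pi,\Ad)\le B\}\gg Q^m.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: a pre-trace formula.} Consider a test function $\Psi=\Psi_\infty\Psi_S\Psi_q\Psi'$ on $H(\A)/\R_+$, with the following factors.
\begin{itemize}
\item $\Psi_\infty$ is smooth, compactly supported and bi-invariant under $\mathrm O(m)$.
\item $\Psi_S$ is a product of fixed conjugate diagonal matrix coefficients of the $\tau_p$, restricted to $|\det h|_p=1$.
\item $\Psi_q(h)$ equals $\kappa(c)\prod_{p\mid q}(p^m-1)$ if $h\in\prod_{p\mid q}H(\Z_p)$ and $eh\equiv ce\pmod q$, and vanishes otherwise.
\item $\Psi'$ lies in the spherical Hecke algebra at the other primes. It is supported on matrices with unit determinant and with denominator dividing an integer $D$.
\end{itemize}
Note that $\Psi_q(1)\asymp Q^m$. Write $\widehat\Psi_\infty(\pi)$ and $\widehat\Psi'(\pi)$ for the eigenvalues on spherical vectors. The operator defined by $\Psi$ maps $L^2([H])$ into the sum of the $\pi\in\cF_q$. Hence
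\[
\sum_{\gamma\in H(\Q)}\Psi(x^{-1}\gamma x)=\sum_{\pi\in\cF_q}\widehat\Psi_\infty(\pi)\widehat\Psi'(\pi)\sum_\phi\lambda_\phi|\phi(x)|^2.
\]
The inner sum runs over $O(1)$ unit vectors in $\pi$, and the $\lambda_\phi$ are the positive eigenvalues of $\Psi_S$.

Integrate over $x\in\mathcal C\times H(\widehat\Z)$, where $\mathcal C$ is a fixed compact neighbourhood of the identity in $H(\R)/\R_+$. The inner sum becomes a number $0\le b(\pi)\ll1$. On the left, $\det\gamma=\pm1$, and $\gamma$ has bounded entries with denominator dividing a fixed multiple of $D$. So there are $O(D^{m^2})$ terms. For $\gamma=-1$ we use $\kappa(-1)\ll1/q$. If $\gamma$ is not scalar, the product of the primes $p\mid q$ modulo which it is scalar is $O(D)$. At every other $p\mid q$, the proportion of lines in $\mathbb F_p^m$ fixed by $\gamma$ is at most $m/p$. Therefore
\begin{equation}\label{pretrace}
\sum_{\pi\in\cF_q}b(\pi)\widehat\Psi_\infty(\pi)\widehat\Psi'(\pi)=c_1\Psi_q(1)\Big(\Psi_\infty(1)\Psi'(1)+O_{\Psi_\infty}\big(\|\Psi'\|_\infty D^{m^2+1}Q^{-1/2}\big)\Big),
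\end{equation}
with a constant $c_1>0$.

Fix $\Psi_\infty=\Psi_0*\Psi_0^*\ne0$. Let $\mathbb P_q$ be the probability measure on $\cF_q$ proportional to $b(\pi)\widehat\Psi_\infty(\pi)$. By \eqref{pretrace}, each $\pi$ has mass $O(Q^{-m})$. It suffices to show that the set in the lemma has probability at least $1/2$.

\emph{Step 2: the archimedean parameter.} Apply \eqref{pretrace} to the Laplacian of $\Psi_\infty$. This shows that the Laplace eigenvalue has bounded mean. So we can fix $T$ with $\mathbb P_q(\|\nu_\pi\|>T)\le1/8$.

For each non-tempered spherical unitary parameter $\nu$ there is a spherical test function $\Xi$ such that $|\widehat\Xi|\le1$ on the tempered spectrum and $|\widehat\Xi(\nu)|>2$. Apply \eqref{pretrace} to $\Psi_\infty*(\Xi*\Xi^*)^{*j}$. By the Plancherel formula, $\mathbb P_q(|\widehat\Xi|>2)\le4^{-j}+o(1)$ for every fixed $j$. By compactness, the set on which $\|\nu_\pi\|\le T$ and $\|\Re\nu_\pi\|\ge\vartheta/2$ has probability $o(1)$. Hence $\mathbb P_q(\cF_q(T))\ge3/4$.

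\emph{Step 3: the small primes.} Let $U_p$ be the Satake matrix of $\pi$, let $\varepsilon=1/(8m^2+8)$, and put
\[
Y(\pi)=\sum_{\substack{p^j\le Q^\varepsilon\\p\notin S,\ p\nmid q}}\frac{|\tr U_p^j|^2-1}{jp^j}.
\]
Since $|\tr U_p^j|^2=\tr U_p^j\tr U_p^{-j}$, the product of two numerators is the eigenvalue of some $\Psi'$ with $D\le Q^{2\varepsilon}$. By the Plancherel formula $\|\Psi'\|_\infty\le\|\Psi'\|_2\ll1$. So \eqref{pretrace} shows that, up to $o(1)$, the mean of $Y^2$ equals its mean under the product of the spherical Plancherel measures.

Under this product measure the contributions of different primes are independent, and that of $p$ is $O(1/p)$. Its mean is $O(1/p^2)$, because $|\tr U_p|^2$ has mean $1+p^{-1}+\dots+p^{1-m}$. Thus $Y^2$ has bounded mean, and there is a constant $B_1$ with $\mathbb P_q(Y>B_1)\le1/4$.

\emph{Step 4: the large primes.} It remains to prove that $L(1,\pi,\Ad)\ll e^{Y(\pi)}$ for $\pi\in\cF_q(T)$. We use the positivity argument of \cite{XLi,ST}. Let $\mathcal Z(s)=L(s,\pi\times\widetilde\pi)$. Its conductor is $Q^{O(1)}$, and $\log\mathcal Z$ has non-negative Dirichlet coefficients. All zeros of the completed function lie in $\Re s\le1$, so the Hadamard factorization gives
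\begin{equation}\label{hadamard}
-\frac{\mathcal Z'}{\mathcal Z}(\sigma)\le\frac1{\sigma-1}+O(\Lambda)\qquad(1<\sigma\le2).
\end{equation}
Integrating from $1$ to $1+1/\Lambda$, we obtain $L(1,\pi,\Ad)\ll\Lambda^{-1}\mathcal Z(1+1/\Lambda)$.

In $\log\mathcal Z(1+1/\Lambda)$, the prime powers above $Q^\varepsilon$ contribute at most $(\varepsilon\Lambda)^{-1}$ times the left-hand side of \eqref{hadamard} at $\sigma=1+1/\Lambda$. This is $O(1)$. The primes in $S$ contribute $O(1)$, and those dividing $q$ contribute $\ll\sum_{p\mid q}p^{-2\vartheta}\le1$. By Mertens' theorem, the remaining terms contribute at most $Y(\pi)+\log\Lambda+O(1)$. This proves the bound and the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Take $T$ and $B$ from Lemma~\ref{lem:count}. Only $O(Q/\ell)$ elements of $\cQ$ are divisible by $\ell$. So there is $c_2>0$ such that, for every large prime $\ell$ and all large $Q$, at least $c_2Q^{n-1}$ representations $\pi\in\cF(Q,T)$ are unramified at $\ell$ and satisfy $L(1,\pi,\Ad)\le B$.

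If such a $\pi$ has $L(1/2,\Pi\times\pi\otimes\eta)=0$ for all $\eta\in\cE_\ell$, it contributes at least $1/B$ to the sum in Theorem~\ref{thm2}. Hence, for $Q$ large in terms of $\ell$, there are $O(Q^{n-1}/\ell)$ of these. Fix $\ell$ so large that this number is at most $c_2Q^{n-1}/2$.

For each remaining $\pi$ choose $\eta\in\cE_\ell$ with $L(1/2,\Pi\times\pi\otimes\eta)\ne0$. The representations $\pi\otimes\eta$ are distinct, because the component at $\ell$ determines $\eta$. They are spherical at infinity and have central character of finite order. Their analytic conductor is at most $c_3Q$, for a constant $c_3$. The theorem follows on taking $Q=X/c_3$.
\end{proof}

\end{document}
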